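\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\step}[2]{\medskip\noindent\textsf{\underline{Step #1}: #2.}}

\begin{document}

\title[The curved multilinear Hilbert transform]{A short proof of the quasi-Banach bounds for the curved multilinear Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\al_1,\dots,\al_n$ be distinct positive reals, let $\beta_1,\dots,\beta_n\neq0$, and put
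$$H(\vec f)(x):=\mathrm{p.v.}\int_\R f_1(x+\beta_1t^{\al_1})\cdots f_n(x+\beta_nt^{\al_n})\,\frac{dt}{t}.$$
We give a short proof that $H$ and its maximal analogue map $L^{p_1}\times\dots\times L^{p_n}$ to $L^r$ when $1<p_j<\infty$ and $\frac1r=\sum_j\frac1{p_j}<2$. For $H$ this is due to Hu and Lie if $n=3$, and to Guo, Li and Zhan if the exponents are integers. Both proofs import a difficult smoothing inequality. Here the smoothing inequality is proved as well, by a direct induction on $n$, and only classical results are quoted.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$, pairwise distinct exponents $\al_1,\dots,\al_n\in(0,\infty)$ and nonzero reals $\beta_j^\pm$. Set $\gamma_j(t):=\beta_j^\pm|t|^{\al_j}$ for $\pm t>0$. This covers both the even and the odd reading of $\beta_jt^{\al_j}$. For Schwartz functions $\vec f=(f_1,\dots,f_n)$ we study
\begin{itemize}
\item the \emph{curved $n$-linear Hilbert transform}
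$$H(\vec f)(x):=\mathrm{p.v.}\int_\R\prod_{j=1}^nf_j(x+\gamma_j(t))\,\frac{dt}t;$$
\item the \emph{curved $n$-sublinear maximal operator}
$$\mathcal M(\vec f)(x):=\sup_{\ep>0}\frac1{2\ep}\int_{-\ep}^{\ep}\prod_{j=1}^n|f_j(x+\gamma_j(t))|\,dt.$$
\end{itemize}

\subsection{Statement of the results}

\begin{thm}\label{main}
If $1<p_1,\dots,p_n<\infty$ and $\frac1r=\sum_j\frac1{p_j}<2$, then $\|H(\vec f)\|_r\lesssim\prod_j\|f_j\|_{p_j}$.
\end{thm}

\begin{thm}\label{max}
If $1<p_1,\dots,p_n\le\infty$ and $\frac1r=\sum_j\frac1{p_j}<2$, then $\|\mathcal M(\vec f)\|_r\lesssim\prod_j\|f_j\|_{p_j}$.
\end{thm}

The case $n=3$ of Theorem \ref{main} is the main theorem of Hu and Lie \cite{HL25}, who also proved Theorem \ref{max}. Our purpose is to give a simpler proof. It works for every $n$ at no extra cost.

The curvature enters through a single-scale estimate. For $\rho\in C_c^\infty(0,\infty)$ and $\vec a\in(\R\setminus\{0\})^n$ let
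$$A(\vec f)(x):=\int\prod_{j=1}^nf_j(x+a_jt^{\al_j})\,\rho(t)\,dt .$$
Call $\vec a$ \emph{$L$-separated} if $|a_j|\ge L|a_{j+1}|$ for all $j<n$. Write $[f]:=\sup_J|\int_Jf|$, where $J$ runs over all bounded intervals. In the next two statements $n=1$ is allowed, and the constants do not depend on $\vec a$ or $L$.

\begin{thm}\label{smooth}
There is $c>0$ with the following property. Let $L\ge1$, let $\vec a$ be $L$-separated, let $|f_j|\le1$ for all $j$, and let $[f_{j_0}]\le|a_{j_0}|/L$ for some $j_0$. Then
$$\int_I|A(\vec f)|\lesssim L^{-c}|I|\qquad\text{for every interval $I$ with }|I|\ge|a_1|.$$
\end{thm}

\begin{cor}\label{smoothLp}
Let $N\ge\max(n,2)$. There is $c>0$ such that, if $L\geq1$, $\vec a$ is $L$-separated and $\widehat{f_{j_0}}$ is supported in $\{|a_{j_0}\xi|\ge L\}$ for some $j_0\le n$, then
$$\|A(f_1,\dots,f_n)\,f_{n+1}\cdots f_N\|_1\lesssim L^{-c}\prod_{j=1}^N\|f_j\|_N .$$
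\end{cor}

\begin{rem}
These statements say nothing when the $|a_j|$ are comparable. For integer exponents they are therefore weaker than the inequalities of \cite{KMPWW,BK}. On the other hand they allow arbitrary real exponents, and they suffice for Theorem \ref{main}.
\end{rem}

\subsection{Earlier work}

We arrange the history by the degree of multilinearity.

\underline{\textsf{Case 1}: $n=2$.} The first bound is due to Li \cite{Li13}. Other curves and other Lebesgue exponents were treated by Lie \cite{Lie15,Lie18} and by Li and Xiao \cite{LX16}.

\underline{\textsf{Case 2}: $n=3$.} Hu and Lie obtained the range $r\ge1$ in \cite{HL23}, where the smoothing inequality is proved by a long time-frequency analysis. In \cite{HL25} they reached $r>\frac12$ by combining that inequality with a curved trilinear square function, shifted maximal operators and restricted weak-type estimates. Both papers give the details for $\vec\al=(1,2,3)$.

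\underline{\textsf{Case 3}: general $n$.} Guo, Li and Zhan \cite{GLZ} proved Theorem \ref{main} for integer exponents, and showed by examples that the threshold $\frac12$ cannot be lowered in general. Their proof develops a theory of translated paraproducts. It rests on the smoothing inequality of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, transferred to the line by Becker and Krause \cite{BK}. That inequality concerns polynomials and is proved by PET induction, concatenation and degree lowering. It also underlies the three-dimensional theorem of Durcik, Fraccaroli and Roos \cite{DFR}. We know of no earlier proof of Theorem \ref{main} for $n\ge4$ and arbitrary real exponents.

\subsection{The ideas of the proof and the plan of the paper}

There are two simplifications.
\begin{itemize}
\item \emph{Smoothing.} When the scales $|a_j|$ are separated, one can translate $x$ by an amount that is invisible to the function living at the largest scale, but not to the others. A single Cauchy--Schwarz inequality then removes that function, and the inductive hypothesis applies to the rest. It shows that they behave locally like pure frequencies. What remains is a linear oscillatory integral.
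\item \emph{Summation over scales.} Apart from $n$ ordinary paraproducts, the sum over scales converges absolutely. For $r\le1$, each term of a positive sum may be replaced by its local average, and these averages are controlled by the Hardy--Littlewood maximal function. No shifted operators or exceptional sets are needed.
\end{itemize}

Several ingredients are borrowed. That a gain limited by the separation of scales is enough was observed in \cite{HL23}. Replacing functions by characters inductively, with the help of dual functions, is an idea of Peluse \cite{Pe} and Peluse--Prendiville \cite{PP}. The passage from autocorrelations to local frequencies follows Christ, Durcik and Roos \cite{CDR}. Lemma \ref{SW} is a variant of the $TT^*$ argument of Stein and Wainger \cite{SW}, and \eqref{concave} is Burkholder's concave function inequality \cite{Bu}. Lemma \ref{single} is proved as in \cite{LX16,GLZ}, and our treatment of the paraproducts is close to those in \cite{HL23,GLZ}.

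Section \ref{sH} deduces Theorem \ref{main} from Corollary \ref{smoothLp}. Section \ref{sS}, which uses only the preliminaries of Section \ref{sH}, proves Theorem \ref{smooth} and Corollary \ref{smoothLp}. Section \ref{sM} proves Theorem \ref{max}.

\section{The curved $n$-linear Hilbert transform}\label{sH}

\subsection{Preliminaries}

We write $e(z)=e^{2\pi iz}$. The \emph{spectrum} of $f$ is the support of $\widehat f$. Fix a smooth even $\varphi$ with $\one_{[-1,1]}\le\varphi\le\one_{[-2,2]}$, and let $P_\la$ be the operator with multiplier $\varphi(\xi/\la)$. Let $M$ be the Hardy--Littlewood maximal operator and $M_qf:=(M|f|^q)^{1/q}$. Constants, including the small exponent $c>0$, may change from line to line and may depend on the curve, the cutoffs and the Lebesgue exponents.

We use the following classical facts.
\begin{enumerate}
\item[(F1)] Let $1<p<\infty$. If $1\le q<\min(p,2)$, then $M_q$ is bounded on $L^p(\ell^2)$. If $b>1$ and $\theta\in C_c^\infty(\R\setminus\{0\})$, then the multipliers $\theta(\xi/(\la b^k))$, $k\in\Z$, map $L^p$ to $L^p(\ell^2)$. The bound is uniform in $\la>0$ and over bounded families of $\theta$. See \cite[Chapters 5 and 6]{Gr1}.

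\item[(F2)] Let $0<r<\infty$ and $b>1$. If finitely many Schwartz functions $u_k$ have spectra in $\{|\xi|\approx\la b^k\}$, then
$$\Big\|\sup_N\Big|\sum_{k\le N}u_k\Big|\Big\|_r\lesssim\|(u_k)\|_{L^r(\ell^2)} .$$
Indeed, once $k$ is restricted to a residue class of large modulus, each partial sum has the form $P_\mu\sum_ku_k$. So the left side is at most a constant times the Hardy space quasi-norm $\|\sum_k u_k\|_{H^r}$. This is bounded by the right side, by Peetre's maximal inequality and the Littlewood--Paley characterization of $H^r$ \cite[\S2.2]{Gr2}.

\item[(F3)] The multilinear Riesz--Thorin theorem holds with inputs in $L^{p_j}$, $1\le p_j\le\infty$, and output in $L^r$, $0<r\le\infty$: the operator norm is a log-convex function of $(1/p_1,\dots,1/p_n,1/r)$. See \cite[\S7.2]{Gr2}.

\item[(F4)] Let $\mathcal V$ be a finite-dimensional normed space of real-analytic, real-valued functions on a connected open set $O\subset\R^m$, and let $\Omega\subset O$ be compact. Then $|\{z\in\Omega:|F(z)|\le\ep\}|\lesssim\ep^c$ for all $F\in\mathcal V$ with $\|F\|=1$. Indeed, near any pair $(F,z)$ some directional derivative, of some order $k$, stays away from zero. On lines in that direction one has van der Corput's sublevel bound $O(\ep^{1/k})$ \cite{CCW}, and compactness finishes the proof.
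\end{enumerate}

Let $\Delta:=\{\vec x\in(0,1)^n:\sum_jx_j<2\}$. We say that an $n$-linear operator has norm $B$ at $(1/p_1,\dots,1/p_n)$ if it maps $L^{p_1}\times\dots\times L^{p_n}$ to $L^r$, $\frac1r=\sum_j\frac1{p_j}$, with norm $O(B)$. The vertices of $\overline\Delta$ are $0$, $\mathbf e_i$ and $\mathbf e_i+\mathbf e_j$ with $i<j$. Hence (F3) gives:
\begin{enumerate}
\item[(I)] If an operator has norm $B_0$ at points arbitrarily close to each vertex, and norm $B_1$ at one point of $\overline\Delta$, then at each point of $\Delta$ it has norm $B_0^{1-\theta}B_1^\theta$. Here $\theta\in(0,1)$ depends only on the points involved.
\end{enumerate}
We also record a change of variables. If $\Gamma_1,\Gamma_2$ are $C^1$ and $|\Gamma_1'-\Gamma_2'|\ge d$ on an interval $U$, then
\begin{equation}\label{pair}
\int_\R\int_U|u(x+\Gamma_1(t))\,v(x+\Gamma_2(t))|\,dt\,dx\le d^{-1}\|u\|_1\|v\|_1 .
\end{equation}

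\subsection{Decomposition of the operator}

Let $\chi(t):=\varphi(t)-\varphi(2t)\geq0$, $\rho(t):=\chi(t)/t$ and $s_{j,k}:=2^{-k\al_j}$. Put
$$A_k(\vec f)(x):=\int\prod_{j=1}^nf_j(x+s_{j,k}\gamma_j(t))\,\rho(t)\,dt .$$
Then $\sum_{|k|\le N}A_k(\vec f)\to H(\vec f)$ pointwise. Fix a large constant $k_0$. By Fatou's lemma it suffices to bound $A_k$ for $|k|<k_0$, and to bound $\sum_{k\in\K}A_k$ uniformly over finite intervals of integers $\K$ contained in $[k_0,\infty)$ or in $(-\infty,-k_0]$.

Given $\K$, relabel the indices so that, with $\eta:=\min_{i\ne j}|\al_i-\al_j|$,
\begin{equation}\label{sep}
s_{j+1,k}\le2^{-\eta|k|}s_{j,k}\qquad(k\in\K,\ j<n).
\end{equation}
We take $k_0$ so large that $|s_{i,k}\gamma_i'-s_{j,k}\gamma_j'|\gtrsim s_{i,k}$ on $\{\frac12\le|t|\le2\}$ whenever $i<j$ and $k\in\K$. Define
$$P_{j,k}:=P_{1/s_{j,k}},\qquad D_{j,k}f(x,t):=f(x+s_{j,k}\gamma_j(t))-P_{j,k}f(x).$$
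Expanding the product gives
\begin{equation}\label{expand}
A_k(\vec f)(x)=\sum_{S\subset\{1,\dots,n\}}\ \prod_{j\notin S}P_{j,k}f_j(x)\int\prod_{j\in S}D_{j,k}f_j(x,t)\,\rho(t)\,dt .
\end{equation}
The term $S=\emptyset$ vanishes because $\rho$ is odd. The terms with $|S|=1$ form the \emph{paraproduct component}, and those with $|S|\ge2$ form the \emph{absolutely convergent component}.

\subsection{Treatment of a single scale}

\begin{lem}\label{single}
For each fixed $k$, the operator $A_k$ is bounded at every point of $\Delta$.
\end{lem}

\begin{proof}
Constants may depend on $k$ here. Let $\Gamma_j:=s_{j,k}\gamma_j$. On each half of $\{\frac12\le|t|\le2\}$, each function $\Gamma_i'-\Gamma_j'$ with $i\neq j$ has at most one zero, and this zero is simple. A Whitney decomposition about these zeros gives intervals $U$, with $O(1)$ of each dyadic size, on which $|\Gamma_i'-\Gamma_j'|\gtrsim|U|$ for all $i\ne j$.

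Let $T_U$ be the part of $A_k$ with $t\in U$. By the inequalities of Minkowski and H\"older, $T_U$ has norm $|U|$ whenever $r\ge1$, in particular at $0$ and at $\mathbf e_i$. Next, partition $\R$ into intervals $I$ of length $|U|$. Fix $t_U\in U$. For $x\in I$ and $t\in U$, the point $x+\Gamma_l(t)$ lies in $I_l:=CI+\Gamma_l(t_U)$. If $|f_l|\le1$ for $l\ne i,j$, then \eqref{pair} gives
$$\int_I|T_U(\vec f)|^{1/2}\le\Big(|U|\int_I|T_U(\vec f)|\Big)^{1/2}\lesssim\|f_i\|_{L^1(I_i)}^{1/2}\|f_j\|_{L^1(I_j)}^{1/2}.$$
Summing in $I$ by Cauchy--Schwarz shows that $T_U$ has norm $1$ at $\mathbf e_i+\mathbf e_j$. By (I), it has norm $|U|^\theta$ at each point of $\Delta$. Finally $\sum_U|U|^{\theta\min(r,1)}<\infty$.
\end{proof}

\subsection{Treatment of the absolutely convergent component}

\begin{prop}\label{abs}
For every $n\ge2$ and every $(1/p_1,\dots,1/p_n)\in\Delta$,
$$\Big\|\sum_{k\in\K}\Big|\int\prod_{j=1}^nD_{j,k}f_j(\cdot,t)\,\rho(t)\,dt\Big|\Big\|_r\lesssim\prod_{j=1}^n\|f_j\|_{p_j}.$$
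\end{prop}

The proof needs a bound for positive sums. Let $A_k^+$ denote $A_k$ with $|\rho|$ in place of $\rho$.

\begin{lem}\label{pos}
There are points $(1/p_1,\dots,1/p_n)\in(0,1)^n$, arbitrarily close to each vertex of $\overline\Delta$, such that for all $g_{j,k}\ge0$
$$\Big\|\sum_{k\in\K}A_k^+(g_{1,k},\dots,g_{n,k})\Big\|_r\lesssim\prod_{j=1}^n\|(g_{j,k})_k\|_{L^{p_j}(\ell^2)} .$$
\end{lem}

\begin{proof}
Write $u_k:=A_k^+(g_{1,k},\dots,g_{n,k})$.

\medskip\noindent\textsf{\underline{Case 1}: the vertex $0$.}
Let all $p_j$ equal $p\ge n$, so that $r=p/n\geq1$. Let $E_{j,k}h(x)$ be the average of $h$ over $|y-x|\le Cs_{j,k}$. H\"older's inequality in $t$ and then in $k$ gives
$$\sum_ku_k\lesssim\prod_j\Big(\sum_kE_{j,k}(g_{j,k}^n)\Big)^{1/n}.$$
For $h_k\ge0$ we have $\|\sum_kE_{j,k}h_k\|_r\lesssim\|\sum_kh_k\|_r$, by duality and the boundedness of $M$ on $L^{r'}$. Since $\ell^2\subset\ell^n$, the claim follows.

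\medskip\noindent\textsf{\underline{Case 2}: the other vertices.}
Fix $i<j$ and $p_i,p_j\in(1,\infty)$ with $\frac1{p_i}+\frac1{p_j}\ge1$. Choose $1<q<\min(p_i,p_j)$, so that $q<2$, and put $\tilde q:=nq'$. For $l\ne i,j$ take any $p_l\in(\tilde q,\infty)$. Such points come arbitrarily close to $\mathbf e_i$, $\mathbf e_j$ and $\mathbf e_i+\mathbf e_j$, and they have $r\le1$.

Let $\E_k$ be the operator that averages over the dyadic intervals of length in $(s_{i,k}/2,s_{i,k}]$. We first show that
\begin{equation}\label{concave}
\Big\|\sum_ku_k\Big\|_r\lesssim\Big\|\sum_k\E_ku_k\Big\|_r .
\end{equation}
Put $W_k:=\sum_{k'\le k}\E_{k'}u_{k'}$ and $W:=\sum_k\E_ku_k$. The grids become finer as $k$ increases, so $W_k$ is constant on the intervals of the $k$th grid. Also $u_k=0$ a.e.\ where $W_k=0$. Since $r\le1$,
$$\int W^{r-1}\sum_ku_k\le\sum_k\int W_k^{r-1}u_k=\int\sum_kW_k^{r-1}(W_k-W_{k-1})\le\frac1r\int W^r .$$
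By H\"older's inequality, $\int(\sum_ku_k)^r\le(\int W^{r-1}\sum_ku_k)^r(\int W^r)^{1-r}$. This proves \eqref{concave}.

Now let $I$ be an interval of the $k$th grid and let $z\in I$. Consider averages with respect to the measure $|I|^{-1}\one_I(x)|\rho(t)|\,dt\,dx$, with each $g_{l,k}$ evaluated at $x+s_{l,k}\gamma_l(t)$. For $l\geq i$ this point lies in $CI$. So by \eqref{pair} the average of $g_{i,k}^qg_{j,k}^q$ is $\lesssim M(g_{i,k}^q)(z)\,M(g_{j,k}^q)(z)$. For $l\ne i,j$ the average of $g_{l,k}^{\tilde q}$ is $\lesssim M(g_{l,k}^{\tilde q})(z)$: integrate first in $t$ if $l<i$, and first in $x$ if $l>i$. H\"older's inequality therefore gives
$$\E_ku_k\lesssim M_qg_{i,k}\cdot M_qg_{j,k}\cdot\prod_{l\ne i,j}M_{\tilde q}\Big(\sup_{k'}g_{l,k'}\Big).$$
Insert this into \eqref{concave}, and apply Cauchy--Schwarz in $k$, H\"older in $x$, and (F1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{abs}]
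\step{I}{Frequency decomposition}
For $m\in\Z$ put
$$P_{j,k,m}:=\begin{cases}P_{2^m/s_{j,k}},&m\le|k|,\\ \Id,&m>|k|,\end{cases}\qquad Q_{j,k,m}:=P_{j,k,m}-P_{j,k,m-1}.$$
Thus all frequencies above $2^{|k|}/s_{j,k}$ are kept in one piece. The function $Q_{j,k,m}f$ has spectrum in $\{s_{j,k}|\xi|\ge2^{m-1}\}$, and it vanishes if $m>|k|+1$. For fixed $m$, at most one $k\in\K$ has $m=|k|+1$. So (F1) gives, uniformly in $m$,
\begin{equation}\label{LP}
\|(Q_{j,k,m}f)_{k\in\K}\|_{L^p(\ell^2)}\lesssim\|f\|_p\qquad(1<p<\infty).
\end{equation}
We have $D_{j,k}=\sum_{m\in\Z}D_{j,k,m}$, where
$$D_{j,k,m}f(x,t):=Q_{j,k,m}f(x+s_{j,k}\gamma_j(t))-\one_{m\le0}\,Q_{j,k,m}f(x).$$
For $\vec m\in\Z^n$ and arbitrary measurable $|\ep_k(x)|\le1$, define the $n$-linear operator
$$V_{\vec m}(\vec f)(x):=\sum_{k\in\K}\ep_k(x)\int\prod_jD_{j,k,m_j}f_j(x,t)\,\rho(t)\,dt .$$
It suffices to show that $V_{\vec m}$ has norm $2^{-c\max_j|m_j|}$ at each point of $\Delta$.

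\step{II}{Bounds near the vertices}
For $t\in\operatorname{supp}\rho$,
$$|D_{j,k,m}f(x,t)|\lesssim2^{\min(m,0)}\,M(Q_{j,k,m}f)(x+s_{j,k}\gamma_j(t)).$$
For $m\le0$ this follows from the mean value theorem, because $Q_{j,k,m}f$ has spectrum in $\{s_{j,k}|\xi|\le2^{m+1}\}$. By Lemma \ref{pos}, (F1) and \eqref{LP}, $V_{\vec m}$ has norm $B_0:=\prod_j2^{\min(m_j,0)}$ at points arbitrarily close to each vertex.

\step{III}{Decay at one point}
Let $m^*:=\max(m_1,\dots,m_n,0)$. We claim that
\begin{equation}\label{decay}
\Big\|\int\prod_jD_{j,k,m_j}f_j(\cdot,t)\,\rho(t)\,dt\Big\|_1\lesssim2^{-cm^*}\prod_j\|Q_{j,k,m_j}f_j\|_n .
\end{equation}
For bounded $m^*$ this is H\"older's inequality. Otherwise let $m_{j_0}=m^*$. The left side vanishes unless $|k|\ge m^*-1$. Expand the product and split the integral into $t>0$ and $t<0$. Each resulting term has the form in Corollary \ref{smoothLp}, with $N$ equal to the present $n$, with $a_j=\beta_j^\pm s_{j,k}$, and with the function of index $j_0$ inside the integral. By \eqref{sep} the corollary applies with $L\approx2^{\min(\eta,1)m^*}$, which proves \eqref{decay}.

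Sum \eqref{decay} in $k$, using H\"older's inequality, $\ell^2\subset\ell^n$ and \eqref{LP}. We find that $V_{\vec m}$ has norm $B_1:=2^{-cm^*}$ at $(\frac1n,\dots,\frac1n)$. Now apply (I).
\end{proof}

\subsection{Treatment of the paraproduct component}

Fix $i$. Since $\int\rho=0$, we have
$$\int D_{i,k}f(x,t)\rho(t)\,dt=\psi_k*f(x),\qquad\psi_k:=s_{i,k}^{-1}\psi(\cdot/s_{i,k}),$$
where $\psi\in C_c^\infty(\R)$ is the push-forward of $\rho(t)\,dt$ under $-\gamma_i$. In particular $\int\psi=0$.

\begin{prop}\label{para}
If $1<p_j<\infty$ and $\frac1r=\sum_j\frac1{p_j}$, then
$$\Big\|\sum_{k\in\K}(\psi_k*f_i)\prod_{j\ne i}P_{j,k}f_j\Big\|_r\lesssim\prod_j\|f_j\|_{p_j}.$$
\end{prop}

\begin{proof}
Write $\psi=\sum_{m\in\Z}2^{-|m|}\psi^m$, where the functions $\widehat{\psi^m}(2^m\cdot)$ form a bounded family in $C_c^\infty$, supported in $\{\frac12\le|\xi|\le2\}$. It suffices to prove the estimate for $\psi^m$ with the constant $O(1+|m|)$.

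The terms with $|k|\le C(1+|m|)$ contribute at most $O(1+|m|)\prod_jMf_j$, and we remove them from $\K$. By \eqref{sep}, the ratios $2^{|m|}s_{j+1,k}/s_{j,k}$ are then as small as we wish. For $i\le j\le n$ put
$$V^j_N:=\sum_{k\in\K,\ k\le N}(\psi^m_k*f_i)\prod_{l\le j,\ l\ne i}P_{l,k}f_l,\qquad V^j_*:=\sup_{N\in\K}|V^j_N|,\qquad\frac1{r_j}:=\sum_{l\le j}\frac1{p_l}.$$
We show by induction on $j$ that $\|V^j_*\|_{r_j}\lesssim\prod_{l\le j}\|f_l\|_{p_l}$. The case $j=n$ gives the proposition.

For $j=i$, the $k$th summand has spectrum in $\{|\xi|\approx2^m/s_{i,k}\}$. So the claim follows from (F2), (F1) and $|P_{l,k}f_l|\lesssim Mf_l$.

For $j>i$, summation by parts gives
$$V^j_N=V^{j-1}_N\,P_{j,N}f_j-\sum_{k\in\K,\ k<N}V^{j-1}_k\,(P_{j,k+1}-P_{j,k})f_j .$$
The function $V_k^{j-1}$ has spectrum in $\{s_{j,k}|\xi|\le\frac12\}$, and $(P_{j,k+1}-P_{j,k})f_j$ has spectrum in $\{1\le s_{j,k}|\xi|\le2^{1+\al_j}\}$. Hence (F2) applies to the last sum, and
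$$\|V^j_*\|_{r_j}\lesssim\Big\|V^{j-1}_*\Big(Mf_j+\Big(\sum_k|(P_{j,k+1}-P_{j,k})f_j|^2\Big)^{1/2}\Big)\Big\|_{r_j}\lesssim\|V_*^{j-1}\|_{r_{j-1}}\|f_j\|_{p_j}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Lemma \ref{single} handles $|k|<k_0$. Sum \eqref{expand} over $k\in\K$. The terms with $|S|=1$ are bounded by Proposition \ref{para}. If $|S|\ge2$, use $|P_{j,k}f_j|\lesssim Mf_j$ for $j\notin S$, H\"older's inequality, and Proposition \ref{abs} for the subfamily $(f_j)_{j\in S}$. This is allowed because $\sum_{j\in S}1/p_j<2$. \qed

\section{The smoothing inequality}\label{sS}

In this section $\rho$ is any smooth function supported in a compact interval $U\subset(0,\infty)$.

\subsection{A linear oscillatory estimate}

\begin{lem}\label{SW}
Let $\sigma_1,\dots,\sigma_d\in(0,\infty)\setminus\{1\}$ be distinct, and put $\Phi_\xi(t):=\sum_j\xi_jt^{\sigma_j}$. Let $R\ge1$ and $\la\ge R^2$, and suppose that $|f|\le1$ and $[f]\le1/\la$. Define
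$$\mathcal Cf(x):=\sup_{\xi,b}\Big|\int_Uf(x+t)\,e(\Phi_\xi(t))\,b(t)\,dt\Big|,$$
where $\xi\in\R^d$, $|b|\le1$, and $b$ has total variation at most $\la/R$. Then $\int_0^1\mathcal Cf\lesssim R^{-c}$.
\end{lem}

\begin{proof}
If $|\xi|\le\la R^{-1/2}$, integration by parts bounds the integral by $O(\la^{-1}(1+|\xi|+\la/R))=O(R^{-1/2})$. So we may restrict the supremum to $|\xi|\ge\la R^{-1/2}$. By separability, it suffices to treat a measurable choice $(\xi(x),b_x)$, and we absorb the phase of the integral into $b_x$. Substitute $y=x+t$ and apply Cauchy--Schwarz in $y$. It remains to prove that $\int_0^1\int_0^1|K(x,x')|\,dx'dx\lesssim R^{-c}$, where
$$K(x,x'):=\int_Ye(\Psi(y))\,b_x(y-x)\overline{b_{x'}(y-x')}\,dy,\qquad\Psi(y):=\Phi_{\xi(x)}(y-x)-\Phi_{\xi(x')}(y-x'),$$
and $Y:=(x+U)\cap(x'+U)$. By symmetry we consider only pairs with $|\xi(x')|\le|\xi(x)|=:N$. Then $|\Psi''|\lesssim N$.

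Put $\ep:=R^{-1/4}$ and $E(x,x'):=\{y\in Y:|\Psi'(y)|\le2\ep N\}$. Insert the cutoff $1-\varphi(\Psi'/(\ep N))$ and integrate by parts. This gives
$$|K(x,x')|\lesssim|E(x,x')|+\frac{\la/R}{\ep N}+\frac1{\ep^2N}\lesssim|E(x,x')|+R^{-1/4}.$$
By H\"older's inequality, it is now enough to show for each $x$ that
\begin{equation}\label{sublevel}
\int|E(x,x')|^{d+1}\,dx'\lesssim\ep^c .
\end{equation}

Let $V$ be the real span of $t^{\sigma_1-1},\dots,t^{\sigma_d-1}$ on $(0,\infty)$. For $g\in V$ define
$$\Theta_g(s,t_0,\dots,t_d):=\det\big(g(t_l),\ (t_l+s)^{\sigma_1-1},\ \dots,\ (t_l+s)^{\sigma_d-1}\big)_{0\le l\le d}.$$
This function is analytic on the convex set where all $t_l>0$ and $t_l+s>0$. The linear map $g\mapsto\Theta_g$ is injective. To see this, suppose $\Theta_g\equiv0$. Then for each $s$ the $d+1$ functions of $t$ in the determinant are linearly dependent, while the last $d$ are independent. So $g(\cdot+h)\in V$ for every $h>0$, and hence all derivatives of $g$ lie in $V$. If $t^\tau$ occurs in $g^{(m)}$, then $\tau\ne0$ because no $\sigma_j$ equals $1$, and so $t^{\tau-1}$ occurs in $g^{(m+1)}$. As $V$ contains only finitely many powers, $g=0$.

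Now take $g:=\Phi_{\xi(x)}'/N$, which has norm $\approx1$ in $V$. If $y_0,\dots,y_d\in E(x,x')$, put $t_l:=y_l-x$ and $s:=x-x'$. Then $t_l,t_l+s\in U$, and the first column of the determinant is within $O(\ep)$ of the span of the others. Hence $|\Theta_g(s,t_0,\dots,t_d)|\lesssim\ep$, and \eqref{sublevel} follows from (F4).
\end{proof}

\subsection{Treatment of a single frequency}

The next proposition is the inductive step. The functions $f_1,\dots,f_d$ in it are arbitrary bounded functions.

\begin{prop}\label{key}
Let $d\ge1$, and assume Theorem \ref{smooth} for $d$ functions, for all distinct positive exponents and all cutoffs. Let $\al_0,\dots,\al_d>0$ be distinct, let $R\geq1$ and $\la\ge R^2$, and let $(1,a_1,\dots,a_d)$ be $R^2$-separated. Suppose that $|f_j|\le1$ for $1\le j\le d$, and that for $t\in U$
$$|f|\le1,\quad|f'|\le\la,\quad[f]\le1/\la,\qquad|w|\le1,\quad|\partial_xw|\le\la,\quad|\partial_tw|\le\la/R .$$
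Then
$$\int_0^1\Big|\int w(x,t)\,f(x+t^{\al_0})\prod_{j=1}^df_j(x+a_jt^{\al_j})\,\rho(t)\,dt\Big|\,dx\lesssim R^{-c}.$$
\end{prop}

\begin{proof}
After a change of variable in $t$ we may assume $\al_0=1$. We must bound
$$\Lambda(f_0,\dots,f_d):=\iint w(x,t)f(x+t)\,f_0(x)\prod_{j=1}^df_j(x+a_jt^{\al_j})\,\rho(t)\,dt\,dx$$
for $|f_0|\le\one_{[0,1]}$. Let $c_0\le1$ be the exponent in Lemma \ref{SW} for $\sigma_j=\al_j$, and put
$$L:=R^{c_0/2},\qquad\ell_j:=|a_j|/L,\qquad\omega_j:=R|a_j|/\la .$$
Then
\begin{equation}\label{param}
\la\omega_j\le1/R,\qquad\omega_j/\ell_j=RL/\la\le1/L .
\end{equation}
Let $\mathcal J_j$ be a partition of $\R$ into intervals of length $\ell_j$. Call $f_j$ \emph{structured} if on each $J\in\mathcal J_j$ it has the form $e(\theta_Jy)h_J(y)$, where $\theta_J\in\R$, $|h_J|\le1$, and $h_J$ has Lipschitz constant at most $1/\omega_j$. Let $\delta_j$ be the supremum of $|\Lambda|$ over all admissible inputs for which $f_1,\dots,f_j$ are structured. We will prove that
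\begin{equation}\label{chain}
\delta_{j-1}^8\lesssim L^{-c}+\delta_j\quad(1\le j\le d),\qquad\delta_d\lesssim1/L .
\end{equation}
These inequalities give $\delta_0\lesssim R^{-c}$, as required. In Steps I and II we fix $j$ and drop it from $\ell_j,\omega_j,\mathcal J_j$.

\step{I}{Removal of $f$ and $w$}
Write $\Delta_hg(y):=g(y+h)\overline{g(y)}$ and $\kappa(h):=\omega^{-1}(1-|h|/\omega)_+$. Note that $\int\kappa=1$ and $\widehat\kappa\ge0$. We claim that for all admissible inputs
\begin{equation}\label{control}
|\Lambda|^2\lesssim L^{-c}+\int\kappa(h)\sum_{J\in\mathcal J}\Big|\int_J\Delta_hf_j\Big|\,dh .
\end{equation}
Put $u_t(x):=w(x,t)f(x+t)$ and $v_t(x):=f_0(x)\prod_{l=1}^df_l(x+a_lt^{\al_l})$. Since $u_t$ is $2\la$-Lipschitz, \eqref{param} gives
$$\int u_tv_t\,dx=\int u_t(x)\,\frac1\omega\int_0^\omega v_t(x+h)\,dh\,dx+O(1/R).$$
By Cauchy--Schwarz in $x$ and $t$,
\begin{align*}
|\Lambda|^2&\lesssim R^{-2}+\int\kappa(h)\iint\Delta_hv_t(x)\,|\rho(t)|^2\,dt\,dx\,dh\\
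&\le R^{-2}+\int\kappa(h)\int_0^1|A(\Delta_hf_1,\dots,\Delta_hf_d)|\,dx\,dh,
\end{align*}
where $A$ is the $d$-linear average with cutoff $|\rho|^2$. Let $\E$ average over the intervals of $\mathcal J$, and split $\Delta_hf_j=\E\Delta_hf_j+(\Id-\E)\Delta_hf_j$. The first part contributes $O(\|\E\Delta_hf_j\|_1)$ to the inner integral. The second is bounded by $2$ and satisfies $[\,\cdot\,]\le4|a_j|/L$, so it contributes $O(L^{-c})$ by the inductive hypothesis. This proves \eqref{control}.

\step{II}{Replacing $f_j$ by a structured function}
Fix all inputs other than $f_j$, with $f_1,\dots,f_{j-1}$ structured, and write $\Lambda=\int f_jG$. The dual function $G$ is $O(1)$ and is supported in an interval of length $O(1)$. Thus $|\Lambda|^2\lesssim\int\overline GG$, and the right side is the value of $\Lambda$ at $f_j=\overline G$. We apply \eqref{control} to this value.

Put $G_J:=G\one_J$. Only $O(1/\ell)$ of these functions are nonzero, and $\int_J\Delta_hG=\int\Delta_hG_J+O(|h|)$. By \eqref{param} and Cauchy--Schwarz we obtain
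$$|\Lambda|^8\lesssim L^{-c}+\frac1\ell\sum_J\int\kappa(h)\Big|\int\Delta_hG_J\Big|^2dh .$$
By Plancherel's theorem, the $J$th term of the sum equals
$$\iint|\widehat{G_J}(\theta)|^2|\widehat{G_J}(\xi)|^2\,\widehat\kappa(\xi-\theta)\,d\xi\,d\theta .$$
Since $\|G_J\|_2^2\lesssim\ell$, there is $\theta_J$ for which this is
$$\lesssim\ell\int|\widehat{G_J}(\xi)|^2\,\widehat\kappa(\xi-\theta_J)\,d\xi=\ell\int_JG\,g_J,\qquad g_J:=\overline{G_J*(e(\theta_J\cdot)\kappa)}.$$
The function $e(\theta_J\cdot)g_J$ is the convolution of $\kappa$ with a bounded function, and $\|\kappa'\|_1\lesssim1/\omega$. So $g:=\sum_Jg_J\one_J$ is a bounded multiple of a structured function. Therefore
$$|\Lambda|^8\lesssim L^{-c}+\int gG\lesssim L^{-c}+\delta_j,$$
which is the first part of \eqref{chain}.

\step{III}{All inputs structured}
Fix $x$. We can cut $U$ into $O(L)$ intervals on each of which every point $x+a_jt^{\al_j}$ stays in one interval of $\mathcal J_j$. On such a piece,
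$$w(x,t)\prod_{j=1}^df_j(x+a_jt^{\al_j})\,\rho(t)=e(\Phi_\xi(t))\,b(t)$$
for some $\xi\in\R^d$, where $|b|\lesssim1$ and $b$ has Lipschitz constant $O(\la/R)$, because $|a_j|/\omega_j=\la/R$. Extended by zero, $b$ has total variation $O(\la/R)$. By Lemma \ref{SW}, $\delta_d\lesssim L\int_0^1\mathcal Cf\lesssim LR^{-c_0}=1/L$.
\end{proof}

\subsection{Summation over frequencies: proof of Theorem \ref{smooth}}

We argue by induction on $n$. For $n=1$ no inductive hypothesis is used, since Case 2 below does not occur. We may assume that $L$ is large and $|I|=|a_1|$. Multiplying each $f_j$ by $\one_{CI}$ changes nothing on $I$ and preserves the hypotheses, so we may also assume $\|f_j\|_2^2\lesssim|I|$.

Put $R:=L^{1/(n+2)}$, so that $\vec a$ is $R^2$-separated. Write $P^j_\la:=P_{\la/|a_j|}$ and
$$F_j(\nu):=P^j_{\nu R^j}f_j,\qquad\nu\in\{R,2R,4R,\dots\}.$$
These functions are uniformly bounded and tend to $f_j$ in $L^2$. Telescoping,
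$$A(\vec f)=A(F_1(R),\dots,F_n(R))+\sum_{i=1}^n\sum_\nu A\big(F_1(\nu),\dots,F_{i-1}(\nu),\,u,\,F_{i+1}(2\nu),\dots,F_n(2\nu)\big),$$
where $u=u_{i,\nu}:=F_i(2\nu)-F_i(\nu)$. Integration by parts gives $|F_{j_0}(R)|\lesssim[f_{j_0}]R^{n+1}/|a_{j_0}|\le1/R$. So the first term is $O(1/R)$.

Fix $i$ and $\nu$, and put $\la:=\nu R^i\ge R^2$. Then $u$ has spectrum in $\{\la\le|a_i\xi|\le4\la\}$. For $j<i$, the function $F_j(\nu)$ has spectrum in $\{|a_j\xi|\le2\la/R\}$. For $j>i$ we split
$$F_j(2\nu)=P^j_{\la/R}f_j+v_j .$$
Here $v_j=v_{j,i,\nu}$ has spectrum in $\{\la/R\le|a_j\xi|\le4\la R^n\}$. By Plancherel's theorem,
\begin{equation}\label{orth}
\sum_\nu\|u\|_2^2\lesssim|I|,\qquad\sum_\nu\|v_j\|_2^2\lesssim|I|\log R .
\end{equation}
Expanding, we get $O(1)$ terms $T=A(g_1,\dots,g_n)$ with bounded inputs. They are of two kinds.

\medskip\noindent\textsf{\underline{Case 1}: no $v_j$ occurs in $T$.}
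We claim that $|T|\lesssim1/\la$. Choose a cutoff $\zeta$ on $\R^n$, with derivatives $O(1)$, which equals $1$ where $\la\le|\xi_i|\le4\la$ and $|\xi_l|\le2\la/R$ for all $l\neq i$, and is supported where $\la/2\le|\xi_i|\le8\la$ and $|\xi_l|\le4\la/R$. Then
$$T(x)=\int_{\R^n}\check\mu(y)\prod_lg_l(x-a_ly_l)\,dy,\qquad\mu(\xi):=\zeta(\xi)\int e\Big(\sum_l\xi_lt^{\al_l}\Big)\rho(t)\,dt .$$
Since $R$ is large, the phase has derivative $\gtrsim\la$ on the support of $\zeta$. By repeated integration by parts, each derivative of $\mu$ is $O(\la^{-n-1})$. The support of $\mu$ has measure $O(\la^n)$, so $\|\check\mu\|_1\lesssim1/\la$.

\medskip\noindent\textsf{\underline{Case 2}: some $v_j$ occurs in $T$.}
We claim that
\begin{equation}\label{L2}
\int_I|T|\lesssim R^{-c}\|u\|_2\|v_j\|_2+|I|/\la .
\end{equation}
By dilation, and reflection if necessary, we may assume $a_i=1$. By Bernstein's inequality, the function $w(x,t):=\prod_{l<i}g_l(x+a_lt^{\al_l})$ satisfies the hypotheses of Proposition \ref{key} up to a constant factor. Let $Q:=P_{4\la}-P_{\la/2}$, so that $Qu=u$. For any $|\tilde u|\le1$, the function $f=Q\tilde u$ also satisfies those hypotheses up to a constant factor.

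Let $B(\tilde u,\tilde v)$ be $T$ with $u,v_j$ replaced by $Q\tilde u,\tilde v$, and let $I'$ be a unit interval. Proposition \ref{key}, with $d=n-i<n$, and \eqref{pair} give respectively
$$\|B(\tilde u,\tilde v)\|_{L^1(I')}\lesssim R^{-c}\|\tilde u\|_\infty\|\tilde v\|_\infty,\qquad\|B(\tilde u,\tilde v)\|_{L^1(I')}\lesssim\|\tilde u\|_1\|\tilde v\|_1 .$$
By (F3), $\|B(\tilde u,\tilde v)\|_{L^1(I')}\lesssim R^{-c/2}\|\tilde u\|_2\|\tilde v\|_2$. If $C$ is large, the decay of the kernel of $Q$ shows that $T=B(u\one_{CI'},v_j\one_{CI'})+O(1/\la)$ on $I'$. Summing over $O(|I|)$ disjoint unit intervals that cover $I$, and using Cauchy--Schwarz, we obtain \eqref{L2}.

\medskip
Finally we sum over $\nu$ and $i$. By Cauchy--Schwarz and \eqref{orth},
$$\int_I|A(\vec f)|\lesssim\big(R^{-1}+R^{-c}(\log R)^{1/2}\big)|I| .$$
Since $R=L^{1/(n+2)}$, this completes the induction. \qed

\subsection{Proof of Corollary \ref{smoothLp}}

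For bounded $L$ this is H\"older's inequality. So assume that $L$ is large and, by dilation, that $a_1=1$. Let $\E$ average over a grid of intervals of length $\ell:=|a_{j_0}|L^{-1/2}$. We split $f_{j_0}=\E f_{j_0}+(\Id-\E)f_{j_0}$.

Put $\la:=L/(2|a_{j_0}|)$, so that $f_{j_0}=(\Id-P_\la)f_{j_0}$. The operator $\Id-P_\la$ is the derivative of convolution with a kernel of $L^1$ norm $O(1/\la)$. Hence $\E(\Id-P_\la)$ has norm $O(1/(\la\ell))=O(L^{-1/2})$ on $L^\infty$. It is bounded on $L^1$, so $\|\E f_{j_0}\|_N\lesssim L^{-c}\|f_{j_0}\|_N$. H\"older's inequality now handles the first part.

Let $T(f_1,\dots,f_N)$ be the $N$-linear operator of the corollary with $\Id-\E$ inserted in the slot $j_0$. On a unit interval $I$, it depends only on the restrictions of the $f_j$ to $CI$. Theorem \ref{smooth}, with $L^{1/2}$ in place of $L$, gives
$$\|T(\vec f)\|_{L^1(I)}\lesssim L^{-c}\prod_j\|f_j\|_{L^\infty(CI)} .$$
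Next set $a_j=0$ for $j>n$. H\"older's inequality for the measure $|f_1(x+t^{\al_1})\rho(t)|\,dt\,dx$, followed by \eqref{pair}, gives
$$\|T(\vec f)\|_{L^1(I)}\lesssim\|f_1\|_{L^1(CI)}\prod_{j\ge2}\|f_j\|_{L^{N-1}(CI)}\lesssim\prod_j\|f_j\|_{L^{N-1}(CI)} ;$$
the factor $\Id-\E$ is harmless, being local and bounded on every $L^p$. By (F3),
$$\|T(\vec f)\|_{L^1(I)}\lesssim L^{-c/N}\prod_j\|f_j\|_{L^N(CI)}.$$
Summing over a partition of $\R$ into unit intervals, with H\"older's inequality, finishes the proof. \qed

\section{The curved $n$-sublinear maximal operator}\label{sM}

We prove Theorem \ref{max}. Inputs with $p_j=\infty$ can be discarded. If at most one input remains, the result follows from the Hardy--Littlewood theorem. By Fatou's lemma we may assume that the remaining $f_j$ are nonnegative Schwartz functions.

Define $A_k$ with $\chi$ in place of $\rho$. Then $\mathcal M(\vec f)\lesssim\sup_kA_k(\vec f)$. The proofs of Lemma \ref{single} and Proposition \ref{abs} did not use the cancellation of $\rho$. They therefore control the scales $|k|<k_0$ and the terms of \eqref{expand} with $|S|\ge2$. The terms with $|S|\le1$ are $O(\prod_jMf_j)$ uniformly in $k$, and H\"older's inequality completes the proof. \qed

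\end{document}
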